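\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}

\title{On covering the cube by simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the least number of simplices with vertices in $\{0,1\}^n$ that cover the cube $[0,1]^n$ is $(\pi/\sqrt e+o(1))^n\sqrt{n!}$. The best earlier upper bound known to us is $O(0.816^n\,n!)$, and our lower bound improves the earlier ones, even for triangulations, by an exponential factor. We also show that the cube has a triangulation with at most $\pi^n\sqrt{n!}$ simplices.

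To construct the covering, we reduce the problem to a translative one. We solve the latter by Nasz\'odi's method: a fractional covering of a fine net is rounded by the greedy algorithm of Lov\'asz and Stein.
\end{abstract}

\maketitle

\section{Introduction}

The cube $[0,1]^n$ splits into $n!$ simplices, one for each ordering of the coordinates. It is an old problem to decide how many simplices are really needed, if their vertices have to be vertices of the cube. The known upper bounds are of the form $c^n\,n!$, while the known lower bounds are of the form $c^n\sqrt{n!}$. We show that the second form is the correct one, and for coverings we also find the value of $c$.

\begin{defn}
A \emph{$0/1$-simplex} in $\R^n$ is the convex hull of $n+1$ affinely independent points of $\{0,1\}^n$. The \emph{simplicial covering number} $\kappa(n)$ is the least number of $0/1$-simplices whose union is $[0,1]^n$. The \emph{simplexity} $\tau(n)$ is the least number of $0/1$-simplices in a triangulation of $[0,1]^n$.
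\end{defn}

Clearly, $\kappa(n)\le\tau(n)$. Our main result is the following.

\begin{thm}\label{thm:cover}
As $n\to\infty$,
\[
\kappa(n)=\left(\frac{\pi}{\sqrt e}+o(1)\right)^n\sqrt{n!}.
\]
\end{thm}

A translate of a $0/1$-simplex is not a $0/1$-simplex, so this does not look like a translative covering problem. However, after a slight shrinking, a $0/1$-simplex may be moved by any vector of a very fine grid, at the price of a few additional vertices. This allows us to cover each small box in the cube by translates of one simplex, using the method of \cite{Na16}.

That simplex must have its centroid near the box, and it should be as large as possible. Throughout the paper, $N=n+1$. By Hadamard's inequality (see Lemma~\ref{lem:moments}), a $0/1$-simplex $S$ with centroid $c$ satisfies
\[
\vol S\le\frac{N^{N/2}}{n!}\prod_{i=1}^n\sqrt{c_i(1-c_i)}.
\]
For $c=(\frac12,\dots,\frac12)$, equality corresponds to Hadamard matrices. We need the fact that the inequality is nearly sharp everywhere.

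\begin{thm}\label{thm:large}
Let $P\subset(0,1)$ be finite, and let $\epsilon>0$. If $n$ is sufficiently large, then for every $p\in P^n$ there is a $0/1$-simplex $S$ whose centroid $c$ satisfies $\|c-p\|_\infty\le\epsilon$, and for which
\[
\vol S\ge e^{-\epsilon n}\,\frac{N^{N/2}}{n!}\prod_{i=1}^n\sqrt{c_i(1-c_i)}.
\]
\end{thm}

The number $\pi$ in Theorem~\ref{thm:cover} thus arises as $\int_0^1(x(1-x))^{-1/2}\,dx$.

Near the boundary of the cube we use a result on triangulations, which holds for arbitrary point sets. Let $A\subset\R^n$ be a finite set that affinely spans $\R^n$. For $\theta\in\R^n$, let $\mu_\theta$ be the probability measure on $A$ with $\mu_\theta(v)$ proportional to $e^{\langle\theta,v\rangle}$, and let $\Sigma_\theta$ be its covariance matrix. Put
\[
J(A)=\int_{\R^n}\sqrt{\det\Sigma_\theta}\,d\theta.
\]

\begin{thm}\label{thm:triang}
The polytope $\conv A$ has a triangulation with vertices in $A$ and with at most $J(A)\sqrt{n!/(n+1)}$ simplices of dimension $n$.
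\end{thm}

\begin{cor}\label{cor:simplexity}
We have
\[
\left(\frac{\pi}{\sqrt e}-o(1)\right)^n\sqrt{n!}\le\tau(n)\le\pi^n\sqrt{\frac{n!}{n+1}}.
\]
In particular, $\tau(n)=(n!)^{1/2+o(1)}$.
\end{cor}

We do not determine the base of the exponential factor for triangulations: it remains between $\pi/\sqrt e=1.905\ldots$ and $\pi$.

Theorem~\ref{thm:triang} is proved in Section~\ref{sec:triang}, Theorem~\ref{thm:large} in Section~\ref{sec:large}, and Theorem~\ref{thm:cover} in Section~\ref{sec:cover}.

\section{History}

The study of $\tau(n)$ goes back to Mara \cite{Ma76}, and was motivated by simplicial algorithms for finding fixed points. Its exact value was determined for $n\le7$, see Hughes and Anderson \cite{HA96}. For surveys, see \cite{Zo05} and \cite{DRS10}.

Haiman \cite{Ha91} used products of triangulations to prove that $\tau(n)=O(c^n\,n!)$ for some $c<1$. The best upper bound that we know of, for $\kappa(n)$ as well as for $\tau(n)$, is the following.

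\begin{thm}[Orden and Santos, \cite{OS03}]
We have $\tau(n)=O(0.816^n\,n!)$.
\end{thm}

To our knowledge, it has been open whether $(\tau(n)/n!)^{1/n}$, or even $(\kappa(n)/n!)^{1/n}$, tends to zero. By Corollary~\ref{cor:simplexity}, both are of order $n^{-1/2}$.

In the other direction, comparing volumes gives $\kappa(n)\ge 2^n\,n!\,N^{-N/2}$. Smith \cite{Sm00} used hyperbolic volume to replace $2^n$ by $\frac12 6^{n/2}$. A stronger bound is known when the simplices do not overlap.

\begin{thm}[Glazyrin, \cite{Gl12}]
A dissection of $[0,1]^n$ into $0/1$-simplices has at least $(n+1)^{(n-1)/2}$ members.
\end{thm}

Written as $(c+o(1))^n\sqrt{n!}$, these three lower bounds have $c=1.213\ldots$, $1.485\ldots$ and $1.648\ldots$, respectively. Theorem~\ref{thm:cover} gives $1.905\ldots$ in all three settings. Like Smith and Glazyrin, we use a weighted volume. Coverings were studied by Bliss and Su \cite{BS05}. They showed that $\kappa(n)$ is a lower bound even for triangulations with additional vertices, so our lower bound applies to those, too.

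The scheme of our covering argument is due to Nasz\'odi \cite{Na16}: pass to a net, use a uniform measure as a fractional covering, and apply the lemma of Lov\'asz and Stein. He used it, among other things, to reprove Rogers' bound on covering densities. Lemma~\ref{lem:translate} adapts it to our setting.

Several other ideas are borrowed. In Section~\ref{sec:triang} we count the facets of a random polytope in the manner of R\'enyi and Sulanke \cite{RS63}. Integrals like $J(A)$ appear in the work of Edelman and Kostlan \cite{EK95} on real zeros of random polynomials. The block matrix in Section~\ref{sec:large} is modelled on the constructions of Wallis \cite{Wa71} and McFarland \cite{Mc73}. Spreading Fourier coefficients by quadratic phases, and then packing the frequencies by a hypergraph matching, is a plan that we recall from recent work of OpenAI on flat Littlewood polynomials; no result of that work is used. The lower bound uses Maurey's empirical method \cite{Pi81}.

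\section{Preliminaries}

We use two results on hypergraphs.

\begin{lem}[Lov\'asz \cite{Lo75}, Stein \cite{St74}]\label{lem:LS}
Consider a finite family of subsets of a finite non-empty set $\Lambda$, each with at most $s$ elements. Suppose that the members have non-negative weights with sum $W$, and that the members containing any given point of $\Lambda$ have total weight at least $1$. Then $\Lambda$ is covered by at most $(1+\ln s)W$ members.
\end{lem}

\begin{lem}[Frankl and R\"odl \cite{FR85}, Pippenger, see \cite{PS89}]\label{lem:nibble}
For every $k$ and $\gamma>0$ there is a $\beta>0$ with the following property. Suppose that in a $k$-uniform hypergraph all vertices have the same degree $D\ge1$, and any two vertices lie in at most $\beta D$ common edges. Then some pairwise disjoint edges cover all but a $\gamma$ fraction of the vertices.
\end{lem}

For $N$ points $v_1,\dots,v_N\in\R^n$, let $V(v_1,\dots,v_N)$ be $n!$ times the volume of their convex hull. This is the absolute value of the determinant of the vectors $(1,v_j)\in\R^N$. The \emph{correlation matrix} of a random vector with non-constant coordinates is its covariance matrix, rescaled to have ones on the diagonal.

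\begin{lem}\label{lem:moments}
Let a random vector in $\R^n$ take the values $v_1,\dots,v_M$ (not necessarily distinct) with probabilities $\lambda_1,\dots,\lambda_M$, and let $\Sigma$ be its covariance matrix. Then
\begin{equation}\label{eq:CB}
\det\Sigma=\sum_{|I|=N}V(v_j:j\in I)^2\prod_{j\in I}\lambda_j.
\end{equation}
If the vector takes values in $\{0,1\}^n$, has mean $c\in(0,1)^n$ and has correlation matrix $R$, then
\begin{equation}\label{eq:had}
\det\Sigma=\det R\cdot\prod_{i=1}^nc_i(1-c_i)\le\prod_{i=1}^nc_i(1-c_i).
\end{equation}
Furthermore, each principal minor of $R$ is at least $\det R$, and each eigenvalue of $R$ is at least $e^{-1}\det R$.
\end{lem}

\begin{proof}
The matrix $\sum_j\lambda_j(1,v_j)(1,v_j)^\top$ has determinant $\det\Sigma$, so \eqref{eq:CB} is the Cauchy--Binet formula. The inequalities of Hadamard and Fischer give \eqref{eq:had} and the claim on minors. Finally, any $n-1$ eigenvalues of $R$ have sum at most $n$, and hence product at most $e$.
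\end{proof}

For a $0/1$-simplex $S$ with centroid $c$, let $\Sigma_S$ and $R_S$ be the covariance and correlation matrices of a uniformly chosen vertex. By the lemma,
\begin{equation}\label{eq:volS}
(n!\vol S)^2=N^N\det\Sigma_S=N^N\det R_S\prod_{i=1}^nc_i(1-c_i).
\end{equation}

We write $s_1(X)\ge s_2(X)\ge\dots$ for the singular values of a matrix $X$, and recall Weyl's inequality $s_{i+j-1}(X+Y)\le s_i(X)+s_j(Y)$. For a function $F:\F_2^m\to\R$, we write $F=\sum_t\widehat F(t)\chi_t$, where $\chi_t(z)=(-1)^{t\cdot z}$. The \emph{spectrum} of $F$ is the set of those $t\neq0$ for which $\widehat F(t)\ne0$.

\section{Proof of the results on triangulations}\label{sec:triang}

\begin{proof}[Proof of Theorem~\ref{thm:triang}]
Give the points $v\in A$ independent random heights $h(v)$, each distributed as the logarithm of a standard exponential variable. Thus $h(v)>y$ with probability $\exp(-e^y)$, and $h(v)$ has density $e^y\exp(-e^y)$.

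Almost surely, no affine function agrees with $h$ at $n+2$ points. Hence the lower faces of $\conv\{(v,h(v)):v\in A\}$ project to a triangulation of $\conv A$. An affinely independent $N$-element set $T\subseteq A$ spans one of its simplices if and only if the affine function $\ell$ that agrees with $h$ on $T$ is smaller than $h$ on $A\setminus T$.

Write $\ell(v)=t+\langle\theta,v\rangle$. The linear map $(t,\theta)\mapsto(\ell(v))_{v\in T}$ has determinant $\pm V(T)$. So the probability that $T$ spans a simplex of the triangulation is
\[
V(T)\int_{\R^n}\int_{\R}\prod_{v\in T}e^{\ell(v)}\cdot\exp\Big(-\sum_{u\in A}e^{\ell(u)}\Big)\,dt\,d\theta
=n!\,V(T)\int_{\R^n}\prod_{v\in T}\mu_\theta(v)\,d\theta.
\]
Here we used $\int_\R e^{Nt}\exp(-Ze^t)\,dt=n!\,Z^{-N}$ with $Z=\sum_{u\in A}e^{\langle\theta,u\rangle}$.

We sum over $T$. Since $\sum_{|T|=N}\prod_{v\in T}\mu_\theta(v)\le1/N!$, the Cauchy--Schwarz inequality and \eqref{eq:CB} yield
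\[
\sum_{|T|=N}V(T)\prod_{v\in T}\mu_\theta(v)\le\sqrt{\frac{\det\Sigma_\theta}{N!}}.
\]
The expected number of $n$-dimensional simplices is therefore at most $J(A)\,n!/\sqrt{N!}$, as required.
\end{proof}

We compute $J$ in the cases that we need. On a product set the measures $\mu_\theta$ are product measures, so $J(A\times A')=J(A)J(A')$. Let $A_b=\{0,e_1,\dots,e_b\}\subset\R^b$, and let $\lambda_0,\dots,\lambda_b$ be the values of $\mu_\theta$ on $A_b$. The map $\theta\mapsto(\lambda_1,\dots,\lambda_b)$ is a diffeomorphism onto the interior of $\conv A_b$. Its derivative is $\Sigma_\theta$, and $\det\Sigma_\theta=\lambda_0\cdots\lambda_b$ by \eqref{eq:CB}. Dirichlet's integral gives
\begin{equation}\label{eq:Jb}
J(A_b)=\int_{\conv A_b}\frac{d\lambda_1\cdots d\lambda_b}{\sqrt{\lambda_0\cdots\lambda_b}}=\frac{\pi^{(b+1)/2}}{\Gamma\left(\frac{b+1}2\right)}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:simplexity}]
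By \eqref{eq:Jb}, $J(\{0,1\}^n)=J(A_1)^n=\pi^n$. The upper bound follows from Theorem~\ref{thm:triang}, and the lower bound from Theorem~\ref{thm:cover}.
\end{proof}

\section{Proof of the result on large simplices}\label{sec:large}

We proceed in three steps. First, we construct an almost Boolean function of given mean whose Fourier coefficients on the spectrum have equal size. Next, we turn it into a $0/1$ matrix with almost uncorrelated columns of that mean. Finally, we combine different means.

\begin{lem}\label{lem:flat}
Let $d\ge2$ be an integer, $p\in\{\frac1d,\dots,\frac{d-1}d\}$ and $\gamma>0$. Then there are integers $m,j_0$ and a non-constant function $F:\F_2^m\to[0,1]$ of mean $p$ such that $F\in\{0,1\}$ at all but a $\gamma$ fraction of the points, and $|\widehat F(t)|=2^{-j_0}/d$ for every $t$ in the spectrum of $F$.
\end{lem}

\begin{proof}
Consider the symmetric random walk with steps $\pm1/d$, started at $p$ and stopped at $0$ and $1$. Choose $H\ge1$ such that it stops within $H$ steps with probability at least $1-\gamma$.

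Take a variable $z_\nu\in\F_2$ for each binary string $\nu$ of length $|\nu|<H$, and let $k$ be the number of these variables. A vector $z\in\F_2^k$ determines a path of strings: we start at the empty string, and from $\nu$ we move on by appending the bit $z_\nu$. At $\nu$ the walk makes the step $(-1)^{z_\nu}/d$, unless it has stopped. Whether it has stopped depends only on $\nu$; if it has not, we call $\nu$ \emph{live}. The final position of the walk is
\[
\phi(z)=p+\frac1d\sum_{\nu\text{ live}}(-1)^{z_\nu}\,\mathbf 1[\text{the path visits }\nu].
\]
It has mean $p$, and lies in $\{0,1\}$ for all but a $\gamma$ fraction of the vectors $z$.

The indicator above is a product of factors $(1\pm(-1)^{z_{\nu'}})/2$ over the proper prefixes $\nu'$ of $\nu$. So the term of $\nu$ is a combination of distinct characters with coefficients $\pm2^{-|\nu|}/d$. In each of these characters, $z_\nu$ is the variable with the longest index, so different terms share no character. Hence, for each $t$ in the spectrum $U_0$ of $\phi$, we have $|\widehat\phi(t)|=2^{-j(t)}/d$ with an integer $j(t)\ge0$.

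Now, we equalize these numbers. For $t\in U_0$, let $K_t$ be the field with $2^{k+j(t)}$ elements, and let $\ell_t$ be an $\F_2$-linear map of $K_t$ onto $t^\perp=\{z\in\F_2^k:t\cdot z=0\}$. On the $\F_2$-vector space $\F_2^k\times\prod_{t\in U_0}K_t^2$, define
\[
F\big(z,(u_t,v_t)_{t\in U_0}\big)=\phi\Big(z+\sum_{t\in U_0}\ell_t(u_tv_t)\Big).
\]
The values of $F$ have the same distribution as those of $\phi$, and
\[
F=p+\sum_{t\in U_0}\widehat\phi(t)\,\chi_t(z)\prod_{t'\in U_0}\chi_t\big(\ell_{t'}(u_{t'}v_{t'})\big).
\]
The factor with $t'=t$ equals $1$. For $t'\neq t$, the function $\chi=\chi_t\circ\ell_{t'}$ is a non-trivial additive character of $K_{t'}$. The average of $\chi(uv+au+bv)$ over $u,v\in K_{t'}$ is $\chi(ab)/|K_{t'}|$, so all Fourier coefficients of $\chi(uv)$ have absolute value $1/|K_{t'}|$.

The terms of different $t$ involve different characters of $z$. Thus every non-zero Fourier coefficient that comes from $t$ has absolute value
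\[
\frac{2^{-j(t)}}d\prod_{t'\ne t}\frac1{|K_{t'}|}=\frac{2^k}d\prod_{t'\in U_0}\frac1{|K_{t'}|},
\]
which does not depend on $t$.
\end{proof}

By the correlation matrix of a matrix, we mean that of a uniformly chosen row.

\begin{lem}\label{lem:matrix}
Let $p\in(0,1)$ and $\epsilon>0$. For every sufficiently large $q$, there is a $0/1$ matrix with $q$ rows and at least $(1-\epsilon)q$ columns such that the mean of each column is within $\epsilon$ of $p$, and the correlation matrix has determinant at least $e^{-\epsilon q}$.
\end{lem}

\begin{proof}
Let $\gamma>0$ be small in terms of $p$ and $\epsilon$. The implied constants below depend only on $p$. Put $d_0=\lceil1/\gamma\rceil$. For each integer $d\in[d_0,2d_0]$, fix a function $F_d$ from Lemma~\ref{lem:flat} whose mean is within $\gamma$ of $p$, and let $U_d$ be its spectrum. Then $\Var F_d=(1+O(\gamma))p(1-p)$. By Parseval's identity,
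\[
|U_d|=(1+O(\gamma))\,4^{j_0(d)}d^2p(1-p).
\]
Every interval $[x,(1+3\gamma)x]$ with $x>0$ contains a number $4^i/d^2$ with $i\in\Z$ and $d_0\le d\le2d_0$. So we can choose $d$ and an integer $M$ with
\begin{equation}\label{eq:size}
(1-O(\gamma))\,q\le\frac{4^M}{|U_d|}\le q.
\end{equation}
As there are finitely many functions $F_d$, we have $M\to\infty$ as $q\to\infty$. Write $F=F_d$ and $U=U_d\subset\F_2^m$, and let $a$ be the common value of $|\widehat F|$ on $U$.

Consider the hypergraph on $\F_2^M\setminus\{0\}$ whose edges are the images of $U$ under injective linear maps $\F_2^m\to\F_2^M$. It is invariant under the doubly transitive group $GL_M(\F_2)$. Thus it is regular of some degree $D$, and any two vertices lie in $D(|U|-1)/(2^M-2)$ edges. By Lemma~\ref{lem:nibble}, for large $q$ there are injective linear maps $\psi_x$, $x\in\Z/L\Z$, such that the sets $\psi_x(U)$ are pairwise disjoint and $L|U|\ge(1-\gamma)2^M$. By \eqref{eq:size}, the number $q_0=L2^M$ lies between $(1-O(\gamma))q$ and $q$.

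Define a $q_0\times q_0$ matrix $B$, with rows and columns indexed by $(\Z/L\Z)\times\F_2^M$, by
\[
B\big((x,z),(y,z')\big)=F\big(\psi_{x+y}^\top(z+z')\big).
\]
The maps $\psi_x^\top$ are onto, so the entries in each column have the same distribution as the values of $F$. Let $B_0$ be obtained from $B$ by subtracting the mean of $F$ from each entry. Let $f_{x,\xi}$ be the unit vector that equals $2^{-M/2}\chi_\xi$ on $\{x\}\times\F_2^M$ and vanishes elsewhere. These vectors are orthonormal, and
\[
B_0=2^M\sum_{x,y}\sum_{t\in U}\widehat F(t)\,f_{x,\psi_{x+y}t}\,f_{y,\psi_{x+y}t}^\top.
\]
By disjointness, no vector occurs twice on the left in this sum, and none occurs twice on the right. So $B_0$ has $L^2|U|\ge(1-O(\gamma))q$ singular values equal to $2^Ma$. Moreover,
\[
(2^Ma)^2=\frac{4^M\Var F}{|U|}\ge(1-O(\gamma))\,qp(1-p).
\]

Replace by $0$ each entry of $B$ that is not $0$ or $1$, and append $q-q_0$ zero rows. We obtain a $0/1$ matrix $A$ with column means $p+O(\gamma)$. Let $A_0$ be obtained from $A$ by subtracting from each column its mean. Then $A_0$ differs from $B_0$, padded with zero rows, by a matrix of rank at most $2$ plus a matrix $E$ whose squared entries sum to at most $\gamma q^2$. For $j=\lceil\sqrt\gamma\,q\rceil$ we have $s_j(E)\le\gamma^{1/4}\sqrt q$. By Weyl's inequality, there is a $k\ge(1-O(\sqrt\gamma))q$ with
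\[
s_k(A_0)\ge(1-O(\gamma^{1/4}))\sqrt{qp(1-p)}.
\]
The columns of $A$ have variance $(1+O(\gamma))p(1-p)$. So the $k$ largest eigenvalues of the correlation matrix of $A$ are at least $1-O(\gamma^{1/4})$.

The sum of the principal $k\times k$ minors of this matrix is the $k$-th elementary symmetric function of its eigenvalues. Hence one of these minors is at least $(1-O(\gamma^{1/4}))^k/\binom{q_0}k$, which exceeds $e^{-\epsilon q}$ if $\gamma$ is small. We keep the corresponding $k$ columns of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $\gamma>0$ be small in terms of $P$ and $\epsilon$. For large $n$, the prime number theorem provides a prime $q$ with $(1+3\gamma)n\le q^2\le(1+4\gamma)n$. For each element of $P$, take a matrix from Lemma~\ref{lem:matrix}, with $\gamma$ in place of $\epsilon$, and index its rows by $\F_q$.

Split the $n$ coordinates into groups of size at most $\lceil(1-\gamma)q\rceil$, so that $p_i$ is constant on each group. This can be done with at most $n/((1-\gamma)q)+|P|\le q$ groups. Label the groups by distinct elements $s\in\F_q$. For $(x,y)\in\F_q^2$, define $v(x,y)\in\{0,1\}^n$ as follows: its coordinates in group $s$ are the first entries of row $y+sx$ of the matrix that belongs to the value of $p_i$ on this group.

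For uniformly chosen $(x,y)$, the variables $y+sx$ are uniform and pairwise independent. So the mean $c'$ of $v(x,y)$ satisfies $\|c'-p\|_\infty\le\gamma$, and its correlation matrix is block diagonal. By Lemma~\ref{lem:moments}, each block has determinant at least $e^{-\gamma q}$. Thus the covariance matrix $\Sigma$ of $v(x,y)$ satisfies
\[
\det\Sigma\ge e^{-\gamma q^2}\prod_{i=1}^nc_i'(1-c_i').
\]
By \eqref{eq:CB}, some $N$ of the $q^2$ points $v(x,y)$ span a $0/1$-simplex $S$ with
\[
(n!\vol S)^2\ge\binom{q^2}{N}^{-1}q^{2N}\det\Sigma\ge\binom{q^2}{N}^{-1}e^{-\gamma q^2}N^N\prod_{i=1}^nc_i'(1-c_i').
\]
Its centroid $c$ satisfies $\|c-c'\|_\infty\le1-N/q^2\le4\gamma$. If $\gamma$ is small enough, then $\|c-p\|_\infty\le\epsilon$, and the right hand side is at least $e^{-2\epsilon n}N^N\prod_ic_i(1-c_i)$.
\end{proof}

\section{Proof of the covering result}\label{sec:cover}

We begin with the lower bound, which does not depend on the previous two sections.

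\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cover}]
Fix $0<\eta<1/2$, and let $\mu$ be the measure on $Q=[\eta,1-\eta]^n$ with density
\[
w(x)=\prod_{i=1}^n\big(x_i(1-x_i)\big)^{-1/2}.
\]
Then $\mu(Q)=\pi_\eta^n$, where $\pi_\eta\to\pi$ as $\eta\to0$. We bound $\mu(S\cap Q)$ for an arbitrary $0/1$-simplex $S$. Let $V=n!\vol S$, and let $y_1(x),\dots,y_N(x)$ be the barycentric coordinates with respect to $S$.

Put $m=\lceil\sqrt n\,\rceil$. For $x\in S$, choose $m$ vertices of $S$ independently with probabilities $y_j(x)$. The expected $\ell_1$-distance of their average from $x$ is at most $n/(2\sqrt m)$. Hence $S\cap Q$ is the union of at most $N^m$ convex sets of $\ell_1$-diameter at most $n/\sqrt m$.

Let $C$ be one of these sets, of positive volume. Let $\bar x\in C$ be its centroid, and put $\lambda_j=y_j(\bar x)>0$. On $Q$, the partial derivatives of $\ln w$ are at most $1/(2\eta)$ in absolute value. Moreover, $V^2\prod_j\lambda_j\le w(\bar x)^{-2}$ by \eqref{eq:CB} and \eqref{eq:had}. Therefore,
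\begin{equation}\label{eq:muC}
\mu(C)\le e^{n/(2\eta\sqrt m)}\,\frac{\vol C}{V\sqrt{\lambda_1\cdots\lambda_N}}.
\end{equation}

The non-negative function $\sum_jy_j/\lambda_j$ has average $N$ on $C$. By Markov's inequality, it is at most $N+1$ on a set $C'\subseteq C$ with $\vol C'\ge\vol C/(N+1)$. The cone
\[
\{t\,(y_1(x),\dots,y_N(x)):x\in C',\ 0\le t\le1\}\subset\R^N
\]
has volume $\vol C'/(NV)$. It lies in the simplex $\{y\ge0:\sum_jy_j/\lambda_j\le N+1\}$, whose volume is $(N+1)^N\lambda_1\cdots\lambda_N/N!$. It follows that
\[
\vol C\le\frac{(N+1)^{N+1}}{n!}\,V\lambda_1\cdots\lambda_N.
\]
We substitute this into \eqref{eq:muC}, use $\lambda_1\cdots\lambda_N\le N^{-N}$, and sum over the sets $C$:
\[
\mu(S\cap Q)\le N^me^{n/(2\eta\sqrt m)}\,\frac{(N+1)^{N+1}}{n!\,N^{N/2}}=e^{o(n)}\frac{e^{n/2}}{\sqrt{n!}}.
\]
Hence $\kappa(n)\ge e^{-o(n)}(\pi_\eta/\sqrt e)^n\sqrt{n!}$, and we let $\eta$ tend to zero.
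\end{proof}

The next lemma is the heart of the upper bound.

\begin{lem}\label{lem:translate}
Let $0<6\rho<\alpha\le1/2$, and let $n\ge2$ satisfy $4ne^{-2n\rho^2}\le1$. Let $S$ be a $0/1$-simplex with centroid $c$ that contains $c+[-r,r]^n$, and let $m$ be an integer with $2^{-m}\le\min\{r/n,\rho\}$. Then the box
\[
B=(1-\alpha)c+[3\rho,\alpha-3\rho]^n
\]
can be covered by at most
\[
8(1+mn)\binom{n+m+2}{n+1}\frac{\alpha^n}{(1-\alpha)^n\vol S}
\]
$0/1$-simplices.
\end{lem}

\begin{proof}
Put $K=(1-\alpha)(S-c)$ and $\delta=\alpha2^{-m}$. We cover $B$ by translates of $K$ by vectors of the grid
\[
G=(1-\alpha)c+\delta\{0,1,\dots,2^m-1\}^n.
\]

First, we show that such a translate is cheap. For $g\in G$ we have $g+K=(1-\alpha)S+\alpha z$, where the coordinates of $z\in[0,1)^n$ have $m$ binary digits. Thus $z=\sum_{l=1}^m2^{-l}u_l$ with $u_l\in\{0,1\}^n$, and
\[
g+K\subseteq\conv\big(S\cup\{0,u_1,\dots,u_m\}\big).
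\]
The right hand side is an $n$-dimensional polytope spanned by at most $n+m+2$ vertices of the cube. By Carath\'eodory's theorem, it is the union of at most $\binom{n+m+2}{n+1}$ $0/1$-simplices.

Next, we discard the outlying parts of $K$. The $i$-th coordinate of a uniform point of $S$ is a sum of $k=Nc_i$ barycentric coordinates, so it is distributed as the $k$-th smallest of $n$ independent uniform points of $[0,1]$. By Hoeffding's inequality, it differs from $c_i$ by more than $\rho$ with probability at most $2e^{-2n\rho^2}\le1/(2n)$. Hence the set
\[
K_0=\left(1-\tfrac1n\right)(1-\alpha)\big((S-c)\cap[-\rho,\rho]^n\big)
\]
has volume at least $\frac18(1-\alpha)^n\vol S$. Let $T=[-\delta/2,\delta/2]^n$. Since $\delta\le(1-\alpha)r/n$, we have $2T\subseteq\frac1nK$, and so $K_0+2T\subseteq K$.

Now, we pass to a net. Let
\[
\Lambda=\big((1-\alpha)c+\delta\Z^n\big)\cap(B+T),\qquad E=\delta\Z^n\cap(K_0+T).
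\]
Then $B\subseteq\Lambda+T$ and $K_0\subseteq E+T$. In particular, $\delta^n|E|\ge\vol K_0$. As $\delta\le\rho$, the set $\Lambda-E$ lies in $(1-\alpha)c+[\rho,\alpha-\rho]^n$, and hence in $G$. So $|E|\le2^{mn}$, and each point of $\Lambda$ belongs to $g+E$ for exactly $|E|$ vectors $g\in G$.

The weights $1/|E|$ on the sets $(g+E)\cap\Lambda$ therefore form a fractional covering of $\Lambda$, of total weight $2^{mn}/|E|\le\alpha^n/\vol K_0$. By Lemma~\ref{lem:LS}, at most $(1+mn)\alpha^n/\vol K_0$ of these sets cover $\Lambda$. Since $E+T\subseteq K$, the corresponding translates of $K$ cover $B$.
\end{proof}

\begin{lem}\label{lem:bulk}
For each integer $b\ge3$ there is a constant $C_b$ such that, for all $n$, the cube $[\frac1b,1-\frac1b]^n$ can be covered by at most $C_b(\pi/\sqrt e)^n\sqrt{n!}$ $0/1$-simplices.
\end{lem}

\begin{proof}
It suffices to consider large $n$. Divide $[\frac1b,1-\frac1b]$ into intervals $[a,a+h]$, $a\in X$, of a small common length $h$. Put
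\[
\rho=h^2,\qquad\alpha=h+8\rho,\qquad p(a)=\frac{a-4\rho}{1-\alpha}.
\]
As $h\to0$, we have $p(a)-a\to0$ uniformly, and
\[
\sigma=\sum_{a\in X}\frac{\alpha}{(1-\alpha)\sqrt{p(a)(1-p(a))}}\longrightarrow\int_{1/b}^{1-1/b}\frac{dx}{\sqrt{x(1-x)}}<\pi.
\]
Fix $h$ so small that $\alpha\le1/2$, all $p(a)$ lie in $(0,1)$, and $\sigma<\pi$. Let $0<\epsilon\le\rho$.

For $(a_1,\dots,a_n)\in X^n$, let $S$ be the simplex given by Theorem~\ref{thm:large} for $p=(p(a_1),\dots,p(a_n))$, and let $c$ be its centroid. Then
\[
\prod_{i=1}^n[a_i,a_i+h]=(1-\alpha)p+[4\rho,\alpha-4\rho]^n\subseteq(1-\alpha)c+[3\rho,\alpha-3\rho]^n.
\]

We check that $S$ is not too thin. By \eqref{eq:volS}, $\det R_S\ge e^{-2\epsilon n}$. Also, $c_i(1-c_i)\ge n/N^2\ge1/(2N)$. By Lemma~\ref{lem:moments}, all eigenvalues of $\Sigma_S$ are at least $e^{-1-2\epsilon n}/(2N)$. A barycentric coordinate of $S$ has the form $1/N+\langle u,x-c\rangle$, and its variance at a random vertex is $u^\top\Sigma_Su\le1/N$. Thus $\|u\|_2^2\le2e^{1+2\epsilon n}$. For large $n$, it follows that all barycentric coordinates are non-negative on $c+[-r,r]^n$, where $r=e^{-2\epsilon n}$.

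So Lemma~\ref{lem:translate} applies with $m=\lceil4\epsilon n\rceil$. For large $n$, it covers the box $\prod_i[a_i,a_i+h]$ by at most
\[
e^{\epsilon'n}\,\frac{n!}{N^{N/2}}\prod_{i=1}^n\frac{\alpha}{(1-\alpha)\sqrt{p(a_i)(1-p(a_i))}}
\]
$0/1$-simplices. Here $\epsilon'$ depends only on $b$, $h$ and $\epsilon$, and tends to zero with $\epsilon$. Choose $\epsilon$ such that $e^{\epsilon'}\sigma\le\pi$, and sum over $X^n$. We obtain at most $\pi^n\,n!\,N^{-N/2}$ simplices, and the inequality $n!\le e^{-n}N^N$ finishes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:cover}]
Fix $b\ge3$, and put $\omega_b=J(A_b)^{1/b}$. By \eqref{eq:Jb}, $\omega_b\to0$ as $b\to\infty$.

The cube $[0,\frac1b]^k$ lies in the product of $\lfloor k/b\rfloor$ copies of $\conv A_b$ and at most one simplex $\conv A_j$ with $j<b$. The vertices of this product belong to $\{0,1\}^k$. By Theorem~\ref{thm:triang}, $[0,\frac1b]^k$ is therefore covered by at most $C_b'\,\omega_b^k\sqrt{k!}$ $0/1$-simplices of $\R^k$, where $C_b'$ depends only on $b$. By symmetry, the same holds if some factors are replaced by $[1-\frac1b,1]$.

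Split each factor of $[0,1]^n$ at $\frac1b$ and $1-\frac1b$. Among the $3^n$ resulting boxes, $\binom nk2^k$ have exactly $k$ outer factors. We cover the outer part of such a box as above, and the inner part by Lemma~\ref{lem:bulk}. The product of a $k$-simplex and an $(n-k)$-simplex has a triangulation into $\binom nk$ simplices without new vertices (see \cite{Ha91}). Writing $\beta=\pi/\sqrt e$, we obtain
\begin{align*}
\kappa(n)&\le C_bC_b'\sum_{k=0}^n\binom nk^2(2\omega_b)^k\beta^{n-k}\sqrt{k!\,(n-k)!}\\
&=C_bC_b'\sqrt{n!}\,\sum_{k=0}^n\binom nk^{3/2}(2\omega_b)^k\beta^{n-k}\\
&\le C_bC_b'\sqrt{n!}\,\Big((2\omega_b)^{2/3}+\beta^{2/3}\Big)^{3n/2}.
\end{align*}
In the last step we used $\sum_kx_k^{3/2}\le(\sum_kx_k)^{3/2}$ for $x_k\ge0$. Since $b$ may be arbitrarily large, $\limsup_{n\to\infty}(\kappa(n)/\sqrt{n!})^{1/n}\le\beta$.
\end{proof}

\end{document}
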